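\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{corres}{Correlation Result}
\newtheorem{conres}{Convexity Result}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Non-collision exponents and Helfrich's law]{Non-collision exponents for many Gaussian processes, and Helfrich's law for stacks of random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability that $N$ independent copies of a Gaussian process, or of a Gaussian field, keep their order over a large region.

For fractional Brownian motion with Hurst index $H$ we show that the non-collision exponent exists for every $N$, and is asymptotic to a constant times $N^{(2H+3)/(2H+1)}$. For integrated Brownian motion the growth is $N^{3/2}$, which proves a conjecture of Xu and Schwarz for all large $N$. We also identify the law that replaces Wigner's semicircle, and we prove Helfrich's law for the free energy of a stack of Gaussian membranes, with a universal constant.

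The proofs rest on a variational formula for the exponent. Once the mean positions are fixed, an entropic form of the Gaussian correlation inequality makes the cost of staying in order almost additive over the particles.
\end{abstract}

\maketitle

\section{Introduction}

In 1959 Karlin and McGregor~\cite{KM} expressed as a determinant the probability that independent copies of a one-dimensional diffusion do not meet. Such systems, which Fisher~\cite{Fi} named vicious walkers, have since become basic objects in statistical mechanics and random matrix theory. Given independent copies $Z_1,\dots,Z_N$ of a continuous process $Z$ with $Z(0)=0$, and starting points $x_1<\dots<x_N$, put
$$ p_N(T):=\p\big(x_1+Z_1(t)<\dots<x_N+Z_N(t)\ \text{ for all } 0\le t\le T\big). $$
The first questions about this quantity are the following.
\begin{itemize}
\item[Q1.] Is there an exponent $\theta_N$ such that $p_N(T)=T^{-\theta_N+o(1)}$ as $T\to\infty$?
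\item[Q2.] If so, how does $\theta_N$ grow with $N$?
\end{itemize}
For Brownian motion the determinant answers both, and gives $\theta_N=N(N-1)/4$ (see \cite{Fi,Gr}).

Much less is known when the walkers have memory. The standard examples are fractional Brownian motion with Hurst index $0<H<1$, and the Riemann--Liouville process
$$ Z(t)=\frac{1}{\Gamma(H+1/2)}\int_0^t (t-u)^{H-1/2}\,dB(u),\qquad H>0, $$
which for $H=3/2$ is integrated Brownian motion. When $N=2$ one has a one-sided barrier problem. Here Sinai~\cite{Si} obtained $\theta_2=1/4$ for integrated Brownian motion, Molchan~\cite{Mo1} obtained $\theta_2=1-H$ for fractional Brownian motion, and Aurzada and Dereich~\cite{AD} proved the existence of $\theta_2$ for Riemann--Liouville processes. See \cite{AS,BMS} for surveys. For large $N$ one understands the weaker event that a single walker keeps the lead. Its exponent has order $\log N$, by work of Li and Shao~\cite{LS} in the Brownian case and of Molchan~\cite{Mo2} in the fractional case. The complete ordering was studied numerically by Xu and Schwarz~\cite{XS} for integrated Brownian motion, and they conjectured that $\theta_N\le N(N-1)/8$. As far as we know, neither Q1 for $N\geq 3$ nor Q2 has been answered for any $H\neq 1/2$.

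Our first theorem answers both questions.

\begin{thm}\label{Walkers}
Let $Z$ be a fractional Brownian motion with $0<H<1$, or a Riemann--Liouville process with $H>0$. For every $N\ge2$ there is a finite number $\theta_N$, independent of the starting points, such that $p_N(T)=T^{-\theta_N+o(1)}$ as $T\to\infty$. Moreover there is a constant $c_Z>0$ such that
$$ \theta_N\sim c_Z\,N^{(2H+3)/(2H+1)}\qquad\text{as } N\to\infty. $$
\end{thm}

Thus $\theta_N$ is comparable with the number of pairs of walkers only when $H=1/2$. For integrated Brownian motion it has order $N^{3/2}$. So the conjecture of Xu and Schwarz holds for all large $N$, and its right hand side is too big by a factor of order $\sqrt N$. We do not prove their inequality for small $N$.

We shall obtain Theorem \ref{Walkers} from results on stationary fields, in which the dimension $d$ of the index set is arbitrary. Throughout, $X_1,X_2,\dots$ are independent copies of a continuous centred Gaussian field $X$ on $\R^d$ with
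\begin{equation}\label{cov}
\E X(t)X(t')=\frac1{(2\pi)^d}\int_{\R^d}e^{i\lambda\cdot(t-t')}f(\lambda)\,d\lambda .
\end{equation}
We assume that for some $A,H>0$,
\begin{equation}\label{hyp}
f \text{ is even, continuous and positive, and } \lim_{|\lambda|\to\infty}|\lambda|^{d+2H}f(\lambda)=A .
\end{equation}
We write $Q_T:=[0,T]^d$ and $\alpha:=d/H$.

The case $d=2$, $H=1$ is the Gaussian model of a membrane with bending rigidity $1/A$. In 1978 Helfrich~\cite{He} predicted that in a stack of such membranes with spacing $a$, the prohibition on crossing costs a free energy $\kappa A/a^2$ per membrane and per unit area, where $\kappa$ is a universal constant. Simulations give $\kappa\approx0.1$ (see \cite{JK}). The rigorous work on entropic repulsion that we know of, which goes back to \cite{BEF}, concerns a bounded number of surfaces. The next theorem establishes Helfrich's law, and its analogue for every $d$ and $H$.

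\begin{thm}\label{Walls}
There is a constant $\kappa=\kappa(d,H)\in(0,\infty)$ with the following property. For every $f$ satisfying \eqref{hyp} and every $W>0$, the upper and lower limits as $T\to\infty$ of
$$ -\frac1{T^d}\log\p\big(0<X_1<\dots<X_N<W \text{ on } Q_T\big) $$
are both asymptotic to $\kappa A^{\alpha/2}N\,(W/N)^{-\alpha}$ as $N\to\infty$.
\end{thm}

Without walls the stack chooses its own width. To describe the outcome we set
\begin{equation}\label{constants}
K:=\kappa A^{\alpha/2},\qquad \omega:=\int_{-1}^1(1-x^2)^{1/\alpha}dx,\qquad R:=\left(\frac{2(1+\alpha)Kf(0)}{\omega^{\alpha}}\right)^{1/(2+\alpha)} .
\end{equation}

\begin{thm}\label{Free}
Assume \eqref{hyp}, and let $E_{N,T}$ be the event that $X_1<\dots<X_N$ on $Q_T$. Then the limit
$\theta_N(f):=-\lim_{T\to\infty}T^{-d}\log\p(E_{N,T})$
exists and is finite for every $N\geq 2$, and
$$ \theta_N(f)\sim\frac{\alpha+2}{3\alpha+2}\cdot\frac{R^2}{2f(0)}\cdot N^{(3d+2H)/(d+2H)}\qquad\text{as } N\to\infty. $$
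\end{thm}

\begin{thm}\label{Shape}
Assume \eqref{hyp}, and put
$$ L:=N^{d/(d+2H)},\qquad \rho(x):=\frac1{\omega R}\left(1-\frac{x^2}{R^2}\right)_+^{H/d}. $$
Then for every bounded Lipschitz function $\phi$ we have
$$ \lim_{N\to\infty}\limsup_{T\to\infty}\frac1{T^d}\int_{Q_T}\E\left(\Big|\frac1N\sum_{i=1}^N\phi\Big(\frac{X_i(t)}{L}\Big)-\int\phi\rho\,\Big|\ \middle|\ E_{N,T}\right)dt=0 . $$
\end{thm}

The exponent in Theorem \ref{Walkers} is $\theta_N(f)$ for the stationary process $e^{-Ht}Z(e^t)$. Hence $c_Z$ is given by Theorem \ref{Free}, with the values of $A$ and $f(0)$ in Appendix \ref{app}. For Brownian motion we have $\alpha=2$, $A=1$ and $f(0)=4$. Comparison with $\theta_N=N(N-1)/4$ then gives $R=2$ and $\kappa(1,1/2)=\pi^2/6$, and $\rho$ is Wigner's semicircle. We do not have a closed form for $\kappa$ in other cases, but \eqref{kappa} encloses it between two sequences that converge to it.

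\vspace{12pt}
Let us describe how the proofs go.

The powers of $N$ are predicted by a scaling argument familiar from \cite{Fi,He}. A surface fluctuates by $a$ over distances of order $a^{1/H}$, so keeping it between neighbours at distance $a$ should cost about $a^{-\alpha}$ per unit volume. Holding it at height $x$ costs $x^2/(2f(0))$. A stack of width $L$ therefore costs about $NL^2+N(N/L)^{\alpha}$, and one optimises in $L$.

To turn this into an asymptotic formula we must cut the system into pieces and put it together again, losing almost nothing. When $N=2$ this is usually done with Slepian's lemma. That is not available here, because adjacent gaps are negatively correlated. Royen's correlation inequality~\cite{Ro} does not apply either, because the event is not symmetric. Our remedy is to separate the cost of moving the \emph{mean} of the field, which is an explicit quadratic form, from the cost of staying in order once the mean is given. The second cost is an infimum of relative entropies over \emph{centred} laws, and for these Courtade~\cite{Co} has recently proved an entropic correlation inequality that needs no symmetry. It makes the cost subadditive over blocks of particles that overlap in one member. Independence makes the same cost superadditive over disjoint blocks. For blocks of $n$ particles the two bounds differ only by a factor $n/(n-1)$, and this produces the constant $\kappa$.

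The centred cost is also convex in the mean, and monotone in the spectral density. The first property lets us replace the mean by a constant, which gives a finite-dimensional variational formula for $\theta_N(f)$. The second shows that, for small gaps, only the tail of $f$ matters. We mention that for a single process above a level, Feldheim, Feldheim and Mukherjee~\cite{FFM} proved the existence of the exponent without assuming positive correlations, by a different method.

\vspace{12pt}
The paper is laid out as follows. Section \ref{tools} collects the Gaussian inequalities that we quote. Section \ref{cost} studies the centred cost and constructs $\kappa$, and section \ref{formula} proves the variational formula. The theorems are deduced in sections \ref{secWalls}, \ref{secFree} and \ref{secWalkers}.

We write $U\ll V$ or $U=O(V)$ when $|U|\le CV$ for a constant $C$, which may depend on $d$, $H$ and any parameters shown as subscripts. For $y\in\R^n$ we write $\Delta y:=(y_2-y_1,\dots,y_n-y_{n-1})$, and inequalities between vectors are meant coordinatewise.

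\section{Gaussian tools and the centred cost of a convex set}\label{tools}

Let $\gamma_\Sigma$ be the centred Gaussian law on $\R^k$ with positive definite covariance $\Sigma$, and let $D(\cdot\|\cdot)$ denote relative entropy. Recall that relative entropy does not increase under measurable maps, that it is superadditive over marginals when the reference measure is a product, and that $D(\nu\|\gamma_\Sigma)\ge-\log\gamma_\Sigma(C)$ if $\nu(C)=1$. If $\nu$ has mean zero and $\nu_h$ is its translate by $h$, then expanding the Gaussian density gives
\begin{equation}\label{shift}
D(\nu_h\|\gamma_\Sigma)=D(\nu\|\gamma_\Sigma)+\tfrac12h^T\Sigma^{-1}h .
\end{equation}

We quote four results. The first is an entropic form of the extension of Royen's inequality by Nakamura and Tsuji~\cite{NT}.

\begin{corres}[{Courtade~\cite[Theorem 1]{Co}}]
Let $\Sigma_0,\dots,\Sigma_r$ be positive definite $k\times k$ matrices, with each $\Sigma_i-\Sigma_0$ positive semidefinite. Let $\nu_1,\dots,\nu_r$ be probability measures on $\R^k$ with mean zero. Then there is a probability measure $\nu_0$ such that $\int\varphi\,d\nu_0\le\int\varphi\,d\nu_i$ for all $i$ and all convex $\varphi$, and
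$$ D(\nu_0\|\gamma_{\Sigma_0})\le\sum_{i=1}^rD(\nu_i\|\gamma_{\Sigma_i}). $$
\end{corres}

\begin{corres}[\v Sid\'ak~\cite{Sid}]
For any countable family of centred, jointly Gaussian variables $\xi_j$ and any $u_j>0$, we have $\p(|\xi_j|\le u_j\ \forall j)\ge\prod_j\p(|\xi_j|\le u_j)$.
\end{corres}

\begin{conres}[McCann~\cite{Mc}]
If $\nu_0,\nu_1$ have finite entropy relative to $\gamma_\Sigma$, they have a coupling $(Y_0,Y_1)$ such that the law $\nu_s$ of $(1-s)Y_0+sY_1$ satisfies
$$ D(\nu_s\|\gamma_\Sigma)\le(1-s)D(\nu_0\|\gamma_\Sigma)+sD(\nu_1\|\gamma_\Sigma),\qquad 0\le s\le1. $$
\end{conres}

\begin{conres}[Brascamp and Lieb~\cite{BL}]
Conditioning $\gamma_\Sigma$ on a convex set of positive measure does not increase the variance of any linear functional.
\end{conres}

For a closed convex set $C\subseteq\R^k$ we define the \emph{centred cost}
$$ \D_\Sigma(C):=\inf\big\{D(\nu\|\gamma_\Sigma):\ \nu \text{ has mean zero and } \nu(C)=1\big\}\in[0,\infty]. $$

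\begin{lem}\label{basic}
Let all the sets below be closed and convex.
\begin{enumerate}[\upshape (a)]
\item We have $\D_\Sigma(C\cap C')\le\D_\Sigma(C)+\D_\Sigma(C')$. Also $\D_\Sigma(C)\le\D_{\Sigma'}(C)$ if $\Sigma'-\Sigma$ is positive semidefinite.
\item If $C$ constrains only some of the coordinates, its cost may be computed in those coordinates alone. If $\Sigma$ is block diagonal with blocks $\Sigma_j$, and $C\subseteq\prod_jC_j$, then $\D_\Sigma(C)\ge\sum_j\D_{\Sigma_j}(C_j)$.
\item If $C+C'\subseteq C''$ then $\D_{\Sigma+\Sigma'}(C'')\le\D_\Sigma(C)+\D_{\Sigma'}(C')$.
\item The function $h\mapsto\D_\Sigma(C+h)$ is convex.
\item We have $-\log\gamma_\Sigma(C+h)\le\frac12h^T\Sigma^{-1}h+\D_\Sigma(C)$. If $C=-C$ then $\D_\Sigma(C)\le-\log\gamma_\Sigma(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
The measure $\nu_0$ in Correlation Result 1 has mean zero, as we see by taking $\varphi$ linear. It gives full mass to every closed convex set that carries some $\nu_i$, as we see by taking $\varphi$ to be the distance to that set. This proves (a).

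For (b), a centred law on some of the coordinates can be extended by giving the others their conditional law under $\gamma_\Sigma$. This preserves the relative entropy. The extension is centred because Gaussian conditional means are linear. The reverse inequality, and the second assertion, follow by taking marginals.

For (c), add two independent vectors whose laws are admissible for $C$ and $C'$. Part (d) follows from Convexity Result 1. The first assertion of (e) follows from \eqref{shift}, and the second from conditioning $\gamma_\Sigma$ on $C$.
\end{proof}

\section{The cost of staying in order with prescribed mean gaps}\label{cost}

\subsection{Definition and first properties}
By a \emph{spectral density} we mean an even, integrable function $g\ge0$ on $\R^d$ with $\int g>0$. Take $n$ independent fields with covariance \eqref{cov}, with $g$ in place of $f$. For a finite set $F\subset\R^d$ let $\Sigma_F$ be the covariance matrix of their values on $F$. It is positive definite, since a non-zero exponential sum vanishes only on a null set. For $I\subseteq\R^d$ and $a:I\to\R^{n-1}$ define
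$$ J_I(g;a):=\sup_{\substack{F\subseteq I\\ F\text{ finite}}}\D_{\Sigma_F}\big(\{y\in(\R^n)^F:\ \Delta y(t)\ge-a(t)\ \forall t\in F\}\big). $$
One should think of $a$ as the vector of mean gaps, and of $y$ as the fluctuation about the mean.

By Lemma \ref{basic}(a),(b), the quantity in the supremum increases with $F$, and $J_I$ is countably subadditive in $I$. For constant $a$, stationarity therefore gives $J_{Q_S}\le\lceil S/T\rceil^dJ_{Q_T}$ for all $S,T>0$. So the limit
$$ J(g;a):=\lim_{T\to\infty}\frac{J_{Q_T}(g;a)}{T^d}=\inf_{T>0}\frac{J_{Q_T}(g;a)}{T^d}\in[0,\infty] $$
exists. When $n=1$ the vector $a$ is empty and $J=0$. Lemma \ref{basic} shows that $J(g;a)$ is convex and non-increasing in $a$, is non-decreasing in $g$, and satisfies
\begin{equation}\label{sum}
J(g+g';a+a')\le J(g;a)+J(g';a').
\end{equation}
Next let $a,a'$ be vectors of any lengths and let $b$ be a single number. Writing concatenation with commas, parts (a) and (b) of the lemma give
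\begin{align}
J(g;a,a')&\le J(g;a)+J(g;a'),\label{sub}\\
J(g;a,b,a')&\ge J(g;a)+J(g;a').\label{super}
\end{align}
In \eqref{sub} the two blocks share a particle, and in \eqref{super} they are disjoint.

The next lemma says that constant gaps are the cheapest.

\begin{lem}\label{average}
If $a:Q_T\to\R^{n-1}$ is continuous and has average $\bar a$, then
$$ T^dJ(g;\bar a)\le J_{Q_T}(g;a). $$
\end{lem}

\begin{proof}
Extend $a$ from $[0,T)^d$ to a $T\Z^d$-periodic function $\tilde a$. Let $k\geq 1$ be an integer and let $F\subset Q_{kT}$ be finite. For each $u\in[0,T)^d$ the set $F+u$ is covered by $(k+1)^d$ period cells. So subadditivity and stationarity give
$$ J_F\big(g;\tilde a(\cdot+u)\big)\le(k+1)^dJ_{Q_T}(g;a). $$
By Lemma \ref{basic}(d), the functions $F\to\R^{n-1}$ that satisfy this bound form a convex set. A convex set in a finite-dimensional space contains the mean of every bounded random vector with values in it. Taking $u$ uniformly at random, we get $J_F(g;\bar a)\le(k+1)^dJ_{Q_T}(g;a)$. Now take the supremum over $F$, divide by $k^d$, and let $k\to\infty$.
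\end{proof}

\subsection{A small ball estimate}
We write $j_n(g;a):=J(g;a,\dots,a)$ for the cost of $n$ particles with all gaps equal to the number $a>0$. If $Y$ is a field with spectral density $g$, put
$$ \psi(g;u):=\limsup_{T\to\infty}\frac1{T^d}\sup_{\substack{F\subset Q_T\\ F\text{ finite}}}\Big(-\log\p\big(\max_F|Y|\le u\big)\Big). $$
Confining each fluctuation to $[-a/2,a/2]$ and using Lemma \ref{basic}(e), we find that
\begin{equation}\label{crude}
j_n(g;a)\le n\,\psi(g;a/2).
\end{equation}
We bound $\psi$ by the usual method of small ball theory, namely a dyadic decomposition and \v Sid\'ak's inequality.

\begin{lem}\label{ball}
Suppose that $g(\lambda)\le B|\lambda|^{-d-2H}\one_{|\lambda|\le\eta}$, where $0<\eta\le\infty$. Then for every $u>0$ we have $\psi(g;u)\ll_{B,u}\min\{1,\eta^{d/2}\}$.
\end{lem}

\begin{proof}
First let $Y$ have variance at most $\sigma^2$, and spectrum in $|\lambda|\le\ell$. Then $Y$ is the sum of its Taylor series about any point $t_0$, and $\partial^{\mathbf k}Y(t_0)$ has variance at most $\sigma^2\ell^{2|\mathbf k|}$ for every multi-index $\mathbf k$. If
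$$ |\partial^{\mathbf k}Y(t_0)|\le v\,\ell^{|\mathbf k|}\,\mathbf k!\,2^{-|\mathbf k|-d}\qquad\text{for all }\mathbf k, $$
then $|Y|\le v$ on $t_0+Q_{1/\ell}$. For any $\beta>0$, a standard normal variable $\xi$ satisfies $-\log\p(|\xi|\le x)\ll_\beta x^{-\beta}$ for all $x>0$, and the series $\sum_{\mathbf k}(2^{|\mathbf k|}/\mathbf k!)^\beta$ converges. Covering $Q_T$ by cubes of side $1/\ell$ and applying Correlation Result 2, we obtain
\begin{equation}\label{band}
-\log\p\big(\sup_{Q_T}|Y|\le v\big)\ll_\beta(T\ell)^d(\sigma/v)^\beta\qquad\text{for } T\ge1/\ell .
\end{equation}

In the general case fix a negative integer $k_0$. Split the field into independent pieces, with spectra in $|\lambda|\le2^{k_0}$ and in $2^{k-1}<|\lambda|\le2^k$ for $k>k_0$. We require the first piece to be at most $u/2$ in absolute value, and the $k$-th to be at most $u/(10(1+k^2))$. These tolerances sum to less than $u$.

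The $k$-th piece has variance $\ll_B2^{-2Hk}$, and it vanishes unless $2^{k-1}<\eta$. Apply \eqref{band} to it with $\beta=d/(4H)$ if $k\le0$, and with $\beta=2d/H$ if $k>0$. In both cases its contribution to $\psi(g;u)$ is $\ll_{B,u}2^{-d|k|/2}$, and summing over $k$ gives the stated bound. The first piece contributes $O_{g,u}(2^{dk_0})$, which tends to zero as $k_0\to-\infty$.
\end{proof}

\subsection{Small gaps and the constant $\kappa$}
Let $g_\eta(\lambda):=|\lambda|^{-d-2H}\one_{|\lambda|>\eta}$, and define
$$ \kappa_n:=\lim_{\eta\downarrow0}j_n(g_\eta;1). $$
The limit exists by monotonicity, and is finite by \eqref{crude} and Lemma \ref{ball}. From \eqref{sub} and \eqref{super} we get $\kappa_{n+n'-1}\le\kappa_n+\kappa_{n'}\le\kappa_{n+n'}$. So by Fekete's lemma,
\begin{equation}\label{kappa}
\kappa:=\lim_{n\to\infty}\frac{\kappa_n}{n}\quad\text{exists, and}\quad\frac{\kappa_n}{n}\le\kappa\le\frac{\kappa_n}{n-1}\quad\text{for all } n\ge2 .
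\end{equation}
This number depends only on $d$ and $H$.

To see that $\kappa>0$, let $g\le g_1$ be a small positive multiple of the indicator function of $[-2\pi,2\pi]^d\setminus[-\pi,\pi]^d$. A field with this spectral density has independent, identically distributed values on $\Z^d$. Lemma \ref{basic}(e), with $h=0$ and $F=Q_T\cap\Z^d$, then gives $j_2(g;1)>0$. Hence $\kappa_2>0$.

\begin{lem}\label{local}
Assume \eqref{hyp}. For fixed $n\ge2$ we have $j_n(f;a)\sim\kappa_nA^{\alpha/2}a^{-\alpha}$ as $a\downarrow0$.
\end{lem}

\begin{proof}
Replacing a field $Y(t)$ by $Y(\tau t)/a$ shows that
\begin{equation}\label{scale}
j_n(g;a)=\tau^{-d}j_n\big(a^{-2}\tau^{-d}g(\cdot/\tau);1\big)\qquad\text{for all } a,\tau>0 .
\end{equation}
In particular $j_n(g_\eta;b)=b^{-\alpha}j_n(g_{\eta b^{1/H}};1)$, which tends to $b^{-\alpha}\kappa_n$ as $\eta\downarrow0$.

Now define $\tau$ by $A\tau^{2H}=a^2$, so that $\tau^{-d}=A^{\alpha/2}a^{-\alpha}$, and put $f_a:=a^{-2}\tau^{-d}f(\cdot/\tau)$. By \eqref{scale} it is enough to show that $j_n(f_a;1)\to\kappa_n$.

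By \eqref{hyp} we have $f_a(\lambda)\le B|\lambda|^{-d-2H}$ everywhere, with $B$ independent of $a$. Also, for fixed $\eta,\delta\in(0,1)$ and all small $a$,
$$ (1+\delta)^{-2}g_\eta\le f_a\one_{|\lambda|>\eta}\le(1+\delta)^2g_\eta . $$
The left hand inequality gives $j_n(f_a;1)\ge j_n(g_\eta;1+\delta)$. In the other direction, \eqref{sum}, \eqref{crude} and Lemma \ref{ball} give
\begin{align*}
j_n(f_a;1)&\le j_n(f_a\one_{|\lambda|>\eta};1-\delta)+j_n(f_a\one_{|\lambda|\le\eta};\delta)\\
&\le j_n\Big(g_\eta;\frac{1-\delta}{1+\delta}\Big)+O_{B,\delta}(n\eta^{d/2}).
\end{align*}
Let $a$, then $\eta$, and then $\delta$ tend to zero.
\end{proof}

We can now determine the cost of placing many particles in a fixed interval. Recall that $K=\kappa A^{\alpha/2}$.

\begin{pro}\label{cell}
Assume \eqref{hyp}, and let $W>0$ and $0<\varepsilon<1$. There is a constant $C=C(f,W,\varepsilon)$ such that the following hold for every $M\ge1$.
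\begin{enumerate}[\upshape (i)]
\item If $m_1\le\dots\le m_M$ lie in an interval of length $W$, then
$$ J(f;\Delta m)\ge(1-\varepsilon)KW^{-\alpha}M^{1+\alpha}-CM. $$
\item We have $j_{M+1}(f;W/M)\le(1+\varepsilon)KW^{-\alpha}M^{1+\alpha}+CM$.
\end{enumerate}
\end{pro}

\begin{proof}
Since $J\ge0$ and $j_{M+1}(f;W/M)<\infty$, we may assume that $M$ is large. By \eqref{kappa} we can fix $n$ such that $\kappa_n/n>(1-\varepsilon)\kappa$ and $\kappa_n/(n-1)<(1+\varepsilon)\kappa$.

For (i), write $a=\Delta m$ and $\ell=M-n+1$, and consider the $\ell$ blocks $\{i,\dots,i+n-1\}$. Those for which $i$ lies in a given class modulo $n$ are disjoint. So \eqref{super} implies that
$$ nJ(f;a)\ge\sum_{i=1}^{\ell}J(f;a_i,\dots,a_{i+n-2}). $$
The average of the $\ell$ gap vectors on the right has $r$-th entry $(m_{\ell+r}-m_r)/\ell\le W/\ell$. By convexity, monotonicity and Lemma \ref{local} we deduce that, as $M\to\infty$,
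$$ J(f;a)\ge\frac\ell n\,j_n(f;W/\ell)\sim\frac{\kappa_n}{n}A^{\alpha/2}W^{-\alpha}M^{1+\alpha}. $$

For (ii), note that adding particles does not reduce the cost, by \eqref{super}. So \eqref{sub} gives
$$ j_{M+1}(f;W/M)\le\Big\lceil\frac M{n-1}\Big\rceil j_n(f;W/M)\sim\frac{\kappa_n}{n-1}A^{\alpha/2}W^{-\alpha}M^{1+\alpha}. \qedhere $$
\end{proof}

\section{A variational formula for the exponent}\label{formula}

From now on $f$ satisfies \eqref{hyp}, and $\mathbf X:=(X_1,\dots,X_N)$. For $h:I\to\R^N$ define the seminorm $\|h\|_I$ by
$$ \|h\|_I^2:=\sup_{F\subseteq I\text{ finite}}h_F^T\Sigma_F^{-1}h_F , $$
where $h_F$ is the restriction of $h$ to $F$. Since
\begin{equation}\label{dual}
h_F^T\Sigma_F^{-1}h_F=\sup_{z}\,(2z\cdot h_F-z^T\Sigma_Fz),
\end{equation}
the quantity in the supremum increases with $F$. If $h$ is a Schwartz function, then Fourier inversion and the Cauchy--Schwarz inequality give
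\begin{equation}\label{CM}
\|h\|_{\R^d}^2\le\frac1{(2\pi)^d}\int\frac{|\hat h(\lambda)|^2}{f(\lambda)}\,d\lambda<\infty .
\end{equation}

\begin{lem}\label{norms}
The following hold as $T\to\infty$.
\begin{enumerate}[\upshape (i)]
\item Let $\delta>0$, and let $\chi\ge0$ be smooth and compactly supported, with $\chi=1$ on $Q_1$ and $\int\chi^2\le1+\delta$. Then for $m\in\R^N$,
$$ \|m\chi(\cdot/T)\|_{\R^d}^2\le(1+\delta+o(1))\,T^d|m|^2/f(0). $$
In particular, the constant function $m$ has $\|m\|^2_{Q_T}\le(1+o(1))T^d|m|^2/f(0)$.
\item Put $c:=1/(1+\sup f)$. Uniformly for continuous $m:Q_T\to\R^N$ with average $\bar m$,
$$ \|m\|_{Q_T}^2\ge(1-o(1))\frac{T^d|\bar m|^2}{f(0)}+c\int_{Q_T}|m-\bar m|^2 . $$
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{CM} by rescaling and dominated convergence, since $1/f$ has polynomial growth.

For (ii) we may treat each coordinate separately, so let $m$ be real valued. For continuous functions $\varphi,v$ on $Q_T$ put
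$$ \Gamma(\varphi,v):=\E\Big(\int_{Q_T}\varphi X\int_{Q_T}vX\Big)=\frac1{(2\pi)^d}\int\hat\varphi\,\overline{\hat v}\,f . $$
Applying \eqref{dual} to Riemann sums gives $\|m\|_{Q_T}^2\ge2\int\varphi m-\Gamma(\varphi,\varphi)$. By Plancherel's theorem we have $\Gamma(v,v)\le\|v\|_2^2\sup f$, and
$$ \Big|\Gamma(1,v)-f(0)\int v\Big|\le\epsilon T^{d/2}\|v\|_2,\quad\text{where}\quad\epsilon^2:=\frac1{(2\pi T)^d}\int|\hat\one_{Q_T}|^2(f-f(0))^2 . $$
The last expression is a Fej\'er mean of a bounded function that tends to zero at the origin, so $\epsilon\to0$.

Take $v=m-\bar m$ and $\varphi=\bar m/f(0)+cv$. Then $2\int\varphi m=2T^d\bar m^2/f(0)+2c\|v\|_2^2$. Since $\int v=0$, we also have
\begin{align*}
\Gamma(\varphi,\varphi)&\le\frac{T^d\bar m^2(f(0)+\epsilon)}{f(0)^2}+\frac{2c\epsilon|\bar m|T^{d/2}\|v\|_2}{f(0)}+c^2\|v\|_2^2\sup f\\
&\le\frac{T^d\bar m^2(f(0)+\epsilon+\epsilon^2)}{f(0)^2}+c\|v\|_2^2 .
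\end{align*}
Subtracting proves (ii).
\end{proof}

The next lemma relates the centred cost to probabilities, in both directions.

\begin{lem}\label{twoways}
\begin{enumerate}[\upshape (i)]
\item Let $h:I\to\R^N$ and $a:I\to\R^{N-1}$. Then
$$ -\log\p\big(\Delta\mathbf X\ge\Delta h-a\text{ on }I\cap\mathbb Q^d\big)\le\tfrac12\|h\|_I^2+J_I(f;a). $$
\item Let $u:Q_T\to\R^N$ be continuous, and let $E$ be an event of positive probability on which $\Delta(\mathbf X+u)\ge0$ throughout $Q_T$. Put $m(t):=\E(\mathbf X(t)\mid E)+u(t)$, and let $\bar m$ be its average over $Q_T$. Then $\Delta\bar m\ge0$, and
$$ -\log\p(E)\ge\tfrac12\|m-u\|_{Q_T}^2+T^dJ(f;\Delta\bar m). $$
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Lemma \ref{basic}(e) on finite sets that increase to $I\cap\mathbb Q^d$.

In (ii) we have $\Delta m\ge0$, and $m$ is continuous because $\mathbf X$ is continuous in $L^2$. Let $F\subset Q_T$ be finite. The conditional law of $\mathbf X_F$ given $E$ has entropy at most $-\log\p(E)$ relative to $\gamma_{\Sigma_F}$, and its mean is $(m-u)_F$. Under this law the centred vector $y=(\mathbf X+u-m)_F$ satisfies $\Delta y\ge-\Delta m$. Hence by \eqref{shift},
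$$ -\log\p(E)\ge\tfrac12\|m-u\|_F^2+J_F(f;\Delta m). $$
Both terms increase with $F$, so we may replace $F$ by $Q_T$. Now apply Lemma \ref{average}.
\end{proof}

For $m\in\R^N$ with $\Delta m\ge0$, define
$$ V(m):=\frac{|m|^2}{2f(0)}+J(f;\Delta m). $$

\begin{pro}\label{variational}
For every $N\ge2$ the limit $\theta_N(f)$ exists, and $\theta_N(f)=\inf V<\infty$. Moreover, if $m(t)=\E(\mathbf X(t)\mid E_{N,T})$ and $\bar m$ is its average over $Q_T$, then as $T\to\infty$ we have
\begin{equation}\label{nearmin}
V(\bar m)\to\theta_N(f)\qquad\text{and}\qquad\frac1{T^d}\int_{Q_T}|m-\bar m|^2\to0 .
\end{equation}
\end{pro}

\begin{proof}
The infimum is finite by \eqref{crude} and Lemma \ref{ball}. Take $z,z'\in\R^N$ with $\Delta z'>\Delta z\ge0$, and apply Lemma \ref{twoways}(i) with $I=Q_T$, $h=z'$ and $a=\Delta z$. By continuity the event there implies $E_{N,T}$. So Lemma \ref{norms}(i) gives
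$$ \limsup_{T\to\infty}\frac{-\log\p(E_{N,T})}{T^d}\le\frac{|z'|^2}{2f(0)}+J(f;\Delta z). $$
Letting $z'\to z$ and optimising over $z$, we see that the upper limit is at most $\inf V$.

On the other hand, Lemma \ref{twoways}(ii) with $u=0$ and Lemma \ref{norms}(ii) give
$$ \frac{-\log\p(E_{N,T})}{T^d}\ge(1-o(1))V(\bar m)+\frac{c}{2T^d}\int_{Q_T}|m-\bar m|^2 . $$
Since $V(\bar m)\ge\inf V$, all of the assertions follow.
\end{proof}

\section{A stack between two walls: Proof of Theorem \ref{Walls}}\label{secWalls}

Let $E$ be the event in the theorem, and let $\kappa$ be defined by \eqref{kappa}. Fix $0<\delta<W/3$ and $0<\varepsilon<1$.

Let $z_1<\dots<z_N$ be equally spaced from $\delta$ to $W-\delta$, and put $a:=(W-3\delta)/(N-1)$. The event $E$ occurs if, throughout $Q_T$, the field $y=\mathbf X-z$ satisfies
$$ \Delta y\ge-(a,\dots,a),\qquad|y_1|\le\delta/2,\qquad|y_N|\le\delta/2 . $$
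Apply Lemma \ref{basic}(a),(e) to these three constraints, on finite sets that increase to a dense subset of $Q_T$. Together with Lemma \ref{norms}(i), this gives
$$ \limsup_{T\to\infty}\frac{-\log\p(E)}{T^d}\le\frac{NW^2}{2f(0)}+j_N(f;a)+2\psi(f;\delta/2). $$
By Proposition \ref{cell}(ii) and Lemma \ref{ball}, the right hand side is at most
$$ (1+\varepsilon)K(W-3\delta)^{-\alpha}N^{1+\alpha}+O_{f,W,\delta,\varepsilon}(N). $$

For the opposite bound, apply Lemma \ref{twoways}(ii) to $E$ with $u=0$. The coordinates of $\bar m$ lie in $[0,W]$, so Proposition \ref{cell}(i) yields
$$ \frac{-\log\p(E)}{T^d}\ge J(f;\Delta\bar m)\ge(1-\varepsilon)KW^{-\alpha}N^{1+\alpha}-O_{f,W,\varepsilon}(N). $$
As $\delta$ and $\varepsilon$ are arbitrary, Theorem \ref{Walls} follows. \qed

\section{The free stack: Proofs of Theorems \ref{Free} and \ref{Shape}}\label{secFree}

Recall that $L=N^{d/(d+2H)}$. Thus $L^2=(N/L)^\alpha$, and both $L$ and $N/L$ tend to infinity. We shall compare $V$ with the functional
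$$ \En(\sigma):=\int_\R\Big(\frac{x^2}{2f(0)}\,\sigma(x)+K\sigma(x)^{1+\alpha}\Big)dx $$
on probability densities $\sigma$.

\begin{lem}\label{minimiser}
The density $\rho$ of Theorem \ref{Shape} minimises $\En$, and
$$ \En(\rho)=\frac{\alpha+2}{3\alpha+2}\cdot\frac{R^2}{2f(0)} . $$
If $\En(\sigma_N)\to\En(\rho)$, then $\sigma_N\to\rho$ in $L^1$.
\end{lem}

\begin{proof}
The definition \eqref{constants} of $R$ ensures that
\begin{equation}\label{EL}
\frac{x^2}{2f(0)}+(1+\alpha)K\rho(x)^\alpha=\frac{\max\{x^2,R^2\}}{2f(0)} .
\end{equation}
The right hand side takes its least value on the support of $\rho$, so its integral against $\sigma-\rho$ is non-negative. It follows that
$$ \En(\sigma)-\En(\rho)\ge K\int\big(\sigma^{1+\alpha}-\rho^{1+\alpha}-(1+\alpha)\rho^\alpha(\sigma-\rho)\big). $$
The integrand is non-negative. By strict convexity and the boundedness of $\rho$, it exceeds a positive constant depending on $\delta$ wherever $\rho-\sigma\ge\delta$. Since $\rho$ has compact support, $\En(\sigma_N)\to\En(\rho)$ therefore implies $\|\sigma_N-\rho\|_1=2\int(\rho-\sigma_N)_+\to0$.

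Finally, a beta integral gives $\int x^2\rho=\alpha R^2/(3\alpha+2)$. Integrating \eqref{EL} against $\rho$ then gives $K\int\rho^{1+\alpha}=R^2/((3\alpha+2)f(0))$, and the value of $\En(\rho)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Free}]
By Proposition \ref{variational} and Lemma \ref{minimiser}, it remains to prove that $\inf V\sim NL^2\En(\rho)$. Fix $0<\varepsilon<1$.

Given $m_1\le\dots\le m_N$, let $M_k$ be the number of the $m_i$ in $[k,k+1)$, for $k\in\Z$. Let $\sigma_m$ be the probability density that equals $M_kL/N$ on $[k/L,(k+1)/L)$. By \eqref{super} and Proposition \ref{cell}(i) with $W=1$,
$$ J(f;\Delta m)\ge(1-\varepsilon)K\sum_kM_k^{1+\alpha}-CN=(1-\varepsilon)KNL^2\int\sigma_m^{1+\alpha}-CN . $$
If $|Lx-m_i|\le1$ then $m_i^2\ge(1-\varepsilon)L^2x^2-1/\varepsilon$. Averaging this over the cell containing $m_i/L$, summing over $i$, and combining the two bounds, we obtain
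\begin{equation}\label{lowerV}
V(m)\ge(1-\varepsilon)NL^2\En(\sigma_m)-O_{f,\varepsilon}(N).
\end{equation}
Since $\En(\sigma_m)\ge\En(\rho)$ and $L\to\infty$, this is the required lower bound.

For the upper bound, consider the $O_f(L)$ consecutive integers $k$ for which
$$ M_k:=\Big\lceil N\int_{k/L}^{(k+1)/L}\rho\Big\rceil $$
is positive. Uniformly in $k$ we have $M_k=(N/L)(\rho(k/L)+o(1))$. Let $m$ list, in increasing order and without repetition, the points $k+j/M_k$ with $0\le j\le M_k$. There are $N'$ of them, where $N<N'\ll_f N$. By \eqref{sub} and Proposition \ref{cell}(ii),
$$ J(f;\Delta m)\le\sum_kj_{M_k+1}(f;1/M_k)\le(1+\varepsilon)K\sum_kM_k^{1+\alpha}+CN' . $$
Comparison with Riemann sums gives $\sum_kM_k^{1+\alpha}\sim NL^2\int\rho^{1+\alpha}$ and $|m|^2\sim NL^2\int x^2\rho$. Since $E_{N',T}\subseteq E_{N,T}$, we conclude that
$$ \theta_N(f)\le\theta_{N'}(f)\le V(m)\le(1+\varepsilon+o(1))NL^2\En(\rho). \qedhere $$
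\end{proof}

\begin{proof}[Proof of Theorem \ref{Shape}]
Let $m(t)$ and $\bar m$ be as in Proposition \ref{variational}. The event $E_{N,T}$ is the increasing union, over $k$, of the events that all gaps are at least $1/k$ on $Q_T$. Each of these is a decreasing intersection of convex events that involve finitely many values of $\mathbf X$. So Convexity Result 2 and dominated convergence show that the conditional variance of $X_i(t)$ given $E_{N,T}$ is at most $\E X(0)^2$. Together with \eqref{nearmin}, this gives
$$ \limsup_{T\to\infty}\frac1{T^d}\int_{Q_T}\E\big(|X_i(t)-\bar m_i|\ \big|\ E_{N,T}\big)\,dt\ll_f1 . $$
We may therefore replace $X_i(t)$ by $\bar m_i$ in the theorem, with an error $O_{f,\phi}(1/L)$. With a further error $O_\phi(1/L)$ we may replace $N^{-1}\sum_i\phi(\bar m_i/L)$ by $\int\phi\,\sigma_{\bar m}$.

By \eqref{nearmin} we have $V(\bar m)\le\theta_N(f)+1$ once $T$ is large in terms of $N$. For any sequence of vectors $z\in\R^N$ with $V(z)\le\theta_N(f)+1$, the bound \eqref{lowerV} and Theorem \ref{Free} show that $\En(\sigma_z)\to\En(\rho)$ as $N\to\infty$. Hence $\sigma_z\to\rho$ in $L^1$ by Lemma \ref{minimiser}, and the theorem follows.
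\end{proof}

\section{Walkers with memory: Proof of Theorem \ref{Walkers}}\label{secWalkers}

Take $d=1$ and $X_i(t):=e^{-Ht}Z_i(e^t)$. These processes are stationary, and we check in Appendix \ref{app} that their spectral density $f$ satisfies \eqref{hyp} with the same $H$. Writing $x=(x_1,\dots,x_N)$, we have $p_N(e^T)=\p(E)$, where
$$ E:=\big\{\Delta\mathbf X(t)+e^{-Ht}\Delta x>0\ \text{ for all } -\infty<t\le T\big\}. $$
In view of Theorem \ref{Free}, it is enough to show that $-T^{-1}\log\p(E)\to\theta_N(f)$. Fix $0<\delta<1$.

First take any $z\in\R^N$ with $\Delta z\ge0$, and let $b>0$ be half the smallest entry of $\Delta x$. Apply Lemma \ref{twoways}(i) with $I=(-\infty,T]$, with $h=z\chi(\cdot/T)$ as in Lemma \ref{norms}(i), and with
$$ a(t):=\begin{cases}\Delta z&\text{if }0\le t\le T,\\ be^{-Ht}(1,\dots,1)&\text{if }t<0.\end{cases} $$
Since $\Delta h\ge0$, on the event in that lemma every gap of $\mathbf X$ is non-negative on $[0,T]$, and is at least $-be^{-Ht}$ for $t<0$. So that event implies $E$. Also, by subadditivity and Lemma \ref{basic}(e),
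$$ J_{(-\infty,0)}(f;a)\le-N\sum_{k\ge0}\log\p\Big(\sup_{[0,1]}|X|\le be^{Hk}/2\Big). $$
Each term is finite by Lemma \ref{ball}. The series converges by Markov's inequality, since the supremum of a continuous Gaussian process on $[0,1]$ is integrable. Hence
$$ \limsup_{T\to\infty}\frac{-\log\p(E)}T\le(1+\delta)\inf_zV(z)=(1+\delta)\theta_N(f). $$

For the opposite bound, let $u$ be a Schwartz function that equals $e^{-Ht}x$ for $t\ge0$, and apply Lemma \ref{twoways}(ii). The triangle inequality and \eqref{CM} give
$$ \|m-u\|_{Q_T}^2\ge(1-\delta)\|m\|_{Q_T}^2-\delta^{-1}\|u\|_{\R}^2=(1-\delta)\|m\|_{Q_T}^2-O_{f,u,\delta}(1). $$
So by Lemma \ref{norms}(ii),
$$ \frac{-\log\p(E)}T\ge(1-\delta-o(1))V(\bar m)-o(1)\ge(1-\delta)\theta_N(f)-o(1). $$
Letting $\delta\to0$ completes the proof. \qed

\appendix

\section{The two spectral densities}\label{app}

We recall the standard computation of the spectral density of $X(t)=e^{-Ht}Z(e^t)$.

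For fractional Brownian motion, normalised by $\E Z(1)^2=1$, the covariance $r(t)=\E X(0)X(t)$ satisfies
$$ 2r(t)=e^{Ht}+e^{-Ht}-e^{Ht}(1-e^{-t})^{2H},\qquad t\ge0 . $$
Hence for $\operatorname{Re}z>H$ we have
$$ 2\int_0^\infty r(t)e^{-zt}dt=\frac{2z}{z^2-H^2}-\frac{\Gamma(2H+1)\Gamma(z-H)}{\Gamma(z+H+1)} . $$
As $r$ decays exponentially, this identity continues analytically to $z=i\lambda$. Taking real parts and using the reflection formula, we find
$$ f(\lambda)=\frac{A}{\pi}\cosh(\pi\lambda)\,|\Gamma(-H+i\lambda)|^2,\qquad A:=\Gamma(2H+1)\sin(\pi H). $$
By Stirling's formula \eqref{hyp} holds with this $A$, and $f(0)=A\,\Gamma(-H)^2/\pi$.

For the Riemann--Liouville process, the substitution $u=e^v$ exhibits $X$ as the convolution of white noise with the kernel $e^{-t/2}(1-e^{-t})^{H-1/2}\one_{t>0}/\Gamma(H+1/2)$. The Fourier transform of this kernel is a beta integral, and we get
$$ f(\lambda)=\frac{|\Gamma(1/2+i\lambda)|^2}{|\Gamma(1+H+i\lambda)|^2} . $$
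So \eqref{hyp} holds with $A=1$, and $f(0)=\pi/\Gamma(1+H)^2$.

\begin{thebibliography}{99}

\bibitem{AD} F. Aurzada and S. Dereich, \emph{Universality of the asymptotics of the one-sided exit problem for integrated processes.} Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{49} (2013), 236--251.

\bibitem{AS} F. Aurzada and T. Simon, \emph{Persistence probabilities and exponents.} L\'evy Matters V, Lecture Notes in Math. \textbf{2149}, Springer, 2015, 183--224.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation.} J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{BMS} A. J. Bray, S. N. Majumdar and G. Schehr, \emph{Persistence and first-passage properties in nonequilibrium systems.} Adv. Phys. \textbf{62} (2013), 225--361.

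\bibitem{BEF} J. Bricmont, A. El Mellouki and J. Fr\"ohlich, \emph{Random surfaces in statistical mechanics: roughening, rounding, wetting, \dots} J. Stat. Phys. \textbf{42} (1986), 743--798.

\bibitem{Co} T. A. Courtade, \emph{Convex-order minorants and Gaussian correlation inequalities.} Preprint, arXiv:2612.29273.

\bibitem{FFM} N. Feldheim, O. Feldheim and S. Mukherjee, \emph{Persistence and ball exponents for Gaussian stationary processes.} arXiv:2112.04820.

\bibitem{Fi} M. E. Fisher, \emph{Walks, walls, wetting, and melting.} J. Stat. Phys. \textbf{34} (1984), 667--729.

\bibitem{Gr} D. J. Grabiner, \emph{Brownian motion in a Weyl chamber, non-colliding particles, and random matrices.} Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{35} (1999), 177--204.

\bibitem{He} W. Helfrich, \emph{Steric interaction of fluid membranes in multilayer systems.} Z. Naturforsch. \textbf{33a} (1978), 305--315.

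\bibitem{JK} W. Janke and H. Kleinert, \emph{Fluctuation pressure of a stack of membranes.} Phys. Rev. Lett. \textbf{58} (1987), 144--147.

\bibitem{KM} S. Karlin and J. McGregor, \emph{Coincidence probabilities.} Pacific J. Math. \textbf{9} (1959), 1141--1164.

\bibitem{LS} W. V. Li and Q.-M. Shao, \emph{A normal comparison inequality and its applications.} Probab. Theory Related Fields \textbf{122} (2002), 494--508.

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases.} Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{Mo1} G. M. Molchan, \emph{Maximum of a fractional Brownian motion: probabilities of small values.} Comm. Math. Phys. \textbf{205} (1999), 97--111.

\bibitem{Mo2} G. M. Molchan, \emph{Leadership exponent in the pursuit problem for 1-D random particles.} J. Stat. Phys. \textbf{181} (2020), 952--967.

\bibitem{NT} S. Nakamura and H. Tsuji, \emph{The Gaussian correlation inequality for centered convex sets and the case of equality.} Preprint, 2025.

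\bibitem{Ro} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions.} Far East J. Theor. Stat. \textbf{48} (2014), 139--145.

\bibitem{Sid} Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions.} J. Amer. Statist. Assoc. \textbf{62} (1967), 626--633.

\bibitem{Si} Ya. G. Sinai, \emph{Distribution of some functionals of the integral of a random walk.} Theoret. and Math. Phys. \textbf{90} (1992), 219--241.

\bibitem{XS} S.-L.-Y. Xu and J. M. Schwarz, \emph{Vicious accelerating walkers.} Europhys. Lett. \textbf{96} (2011), 50009.

\end{thebibliography}
\end{document}
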